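\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Prob}[Th]{Problem}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\Zl}{\mathbf{Z}_{\ell}}
\newcommand{\Qlb}{\overline{\mathbf{Q}}_{\ell}}
\newcommand{\Flb}{\overline{\mathbf{F}}_{\ell}}
\newcommand{\ZB}{\mathfrak{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Gal}{\mathrm{Gal}}

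\begin{document}
\title{A Margulis--Platonov theorem in all homological degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simply connected simple group over a global field $F$. We prove that an inclusion of congruence subgroups of $G(F)$ induces an isomorphism on homology in every degree, after inverting the index and the residue characteristics of the anisotropic places, if $F$ is a function field or if $F$ is totally real and $G$ is a form of $\SL_2$. We also obtain a partial unstable excision theorem for $\GL_n$ over local rings of CM fields. The proofs compare the Hecke action with that of the integral Bernstein centre, using Galois representations attached to torsion classes.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Let $F$ be a global field and let $G$ be an absolutely almost simple, simply connected group over $F$. Write $A$ for the finite set of finite places at which $G$ is anisotropic. The group $G_A=\prod_{v\in A}G(F_v)$ is profinite, and $G(F)$ is dense in it. A \textit{congruence subgroup} of $G(F)$ is the preimage of an open subgroup of $G_A$.

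Margulis and Platonov conjectured that every non-central normal subgroup of $G(F)$ is a congruence subgroup (cf. \cite{PR94}, Chapter 9). This was proved for forms of $\SL_2$ in \cite{Mar80}, and the case of inner forms of $\SL_n$ was completed in \cite{Seg99}, \cite{SS02}. Proofs of the general case have recently appeared in the preprints \cite{OA26a}, \cite{OA26b}.

Assume that $A\neq\emptyset$, and let $P$ be the product of the residue characteristics of the places in $A$. The conjecture determines the first homology of congruence subgroups: if $\Gamma$ is the preimage of $K\leq G_A$, then $H_1(\Gamma,\Z)=K^{\mathrm{ab}}$. For a prime $\ell\nmid P$, the group $G_A$ is an extension of a finite $\ell$-group by a group of pro-order prime to $\ell$. Hence the $\ell$-part of $H_1(\Gamma,\Z)$ is unchanged on passing to a congruence subgroup of index prime to $\ell$. We study the same question in higher degrees.

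\begin{Prob}\label{Problem}
Let $\Gamma'\leq\Gamma$ be congruence subgroups of $G(F)$, and put $m=[\Gamma:\Gamma']$. Is the map
\begin{equation}\label{eq_main}
H_i(\Gamma',\Z[1/mP])\to H_i(\Gamma,\Z[1/mP])
\end{equation}
an isomorphism for every $i\geq 0$?
\end{Prob}

The transfer shows that \eqref{eq_main} is surjective, so the question is whether new classes appear in the cover. We do not know a printed statement of the problem in this form. It is the anisotropic counterpart of the excision and rigidity problems for the homology of linear groups (cf. \cite{Cha84}, \cite{Knu01}), and a higher congruence subgroup property in the spirit of \cite{Cal15}. The following was known.

\begin{itemize}
\item For $i=1$ the answer is yes, by the Margulis--Platonov conjecture. The corresponding degree one question for $S$-arithmetic groups, with $S$ of positive density, is treated in \cite{Rap26}.
\item With rational coefficients the answer is yes in all degrees. This follows by passing to the limit, as Borel--Yang do in \cite{BY94}, in the computation of the cohomology of $S$-arithmetic groups by Harder \cite{Har77} and Blasius--Franke--Grunewald \cite{BFG94}. These methods give no information on torsion.
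\item For congruence subgroups of $\GL_n$, the analogous statement holds away from the level when $n$ is large compared to $i$, by Charney \cite{Cha84}.
\end{itemize}
We know of no earlier case of Problem \ref{Problem} that treats torsion in a degree $i\geq 2$.

\subsection{Results of this paper}
We solve the problem in positive characteristic, and in type $A_1$ over totally real fields.

\begin{Th}\label{Thm_intro}
Assume that one of the following holds.
\begin{enumerate}
\item[(a)] $F$ is a global function field.
\item[(b)] $F$ is totally real and $G=\SL_1(B)$ for a quaternion algebra $B$ over $F$.
\end{enumerate}
Then we have the following.
\begin{enumerate}
\item[(i)] The map \eqref{eq_main} is an isomorphism for all $\Gamma'\leq \Gamma$ and all $i\geq 0$.
\item[(ii)] Let $\ell\nmid P$ and let $V$ be a non-trivial simple $\F_\ell[\Gamma]$-module on which some congruence subgroup acts trivially. Then $H_i(\Gamma,V)=H^i(\Gamma,V)=0$ for all $i\geq 0$.
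\end{enumerate}
\end{Th}

The proof does not use the Margulis--Platonov conjecture. It also applies to $S$-arithmetic groups, for suitable sets $S$ of arbitrarily small density (Theorem \ref{Thm_aniso}). The simplest example is as follows.

\begin{Cor}\label{Cor_Hamilton}
Let $\Delta$ be the group of Hamilton quaternions of norm one with rational coordinates. For every subgroup $\Gamma\leq \Delta$ of finite index, the map $H_*(\Gamma,\Z[1/6])\to H_*(\Delta,\Z[1/6])$ is an isomorphism.
\end{Cor}
\begin{proof}
Here $A=\{2\}$, and $G_A$ has a pro-$2$ subgroup of index $3$. By \cite{Mar80}, $\Gamma$ is a congruence subgroup, so Theorem \ref{Thm_intro} applies.
\end{proof}

These homology groups are large. For an odd prime $\ell$, the metaplectic covers of the groups $\SL_2(\Q_q)$ with $q\equiv 1\bmod \ell$ span an infinite-dimensional subspace of $H^2(\Delta,\F_\ell)$, because the metaplectic kernel is finite \cite{PR96}.

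\begin{Rem}
Problem \ref{Problem} is not settled here for the remaining groups over number fields. For those we only reduce it to an expected case of Langlands reciprocity for torsion classes (Definition \ref{Def_rec}).
\end{Rem}

The proof has three steps. Fix $v\in A$ and a prime $\ell$ different from its residue characteristic.
\begin{enumerate}
\item Every homology class of $G(F)$ comes from an $S_0$-arithmetic group with $S_0$ finite. The Hecke eigensystems in the homology of that group also occur in the homology of arithmetic groups. We therefore get Galois representations, which record the action of $G(F_v)$.
\item The map to the homology of $G(F)$ kills $t-\deg(t)$ for every Hecke operator $t$ away from a finite set. Only the eigensystem of the trivial representation can survive.
\item By the Chebotarev density theorem, the semisimple mod $\ell$ Galois representation of this eigensystem is unramified at $v$. Local-global compatibility then forces $G(F_v)$ to act through an $\ell$-group.
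\end{enumerate}
The link between $S$-arithmetic groups and Eisenstein eigenvalues in step (2) is familiar from Ihara's lemma; see \cite{Rib84} and \cite{CV19}. The observation behind step (3), that reduction mod $\ell$ only loses ramification of $\ell$-power order, is that of Carayol \cite{Car89} and Livn\'e \cite{Liv89}.

\subsection{An application to general linear groups}
At a split place, step (3) requires control of the whole Bernstein centre at an Eisenstein maximal ideal. For $\GL_n$ over CM fields this is provided by a theorem of Hevesi \cite{Hev26}.

Let $\mathcal{O}_{(v)}\subset F$ be the local ring at a finite place $v$, with residue field $k_v$ of characteristic $p$. Let $\Gamma(v^r)\leq \GL_n(\mathcal{O}_{(v)})$ be the principal congruence subgroup of level $v^r$. For $r\geq 1$, a uniformiser identifies $\Gamma(v^r)/\Gamma(v^{r+1})$ with $M_n(k_v)$. Its characters are $\psi_\beta(X)=\psi(\mathrm{tr}(\beta X))$, where $\beta\in M_n(k_v)$ and $\psi$ is a fixed non-trivial character of $k_v$.

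\begin{Th}\label{Thm_introGL}
Let $F$ be a CM field and assume that $p$ splits in an imaginary quadratic subfield of $F$. Let $n,r\geq 1$ and $i\geq 0$. If the $\psi_\beta$-eigenspace of $H_i(\Gamma(v^{r+1}),\Z[1/p,\zeta_p])$ is non-zero, then $\beta$ is nilpotent.
\end{Th}

In Charney's stable range only $\beta=0$ occurs. Theorem \ref{Thm_introGL} needs no relation between $i$ and $n$, but our method does not exclude non-zero nilpotent $\beta$.

\section*{Notation and Conventions}
Places are finite unless we say otherwise. For a place $w$, we write $q_w$ for the cardinality of the residue field, and $I_w\leq W_{F_w}$ for the inertia and Weil groups. The absolute Galois group of a field $E$ is $\Gal_E$. Density means Dirichlet density.

For a possibly infinite set $S$ of places, $\A^S$ is the restricted product of the $F_w$ with $w\notin S$. We put $\A^\infty=\A^{\emptyset}$. For a finite set $T$, we put $G_T=\prod_{w\in T}G(F_w)$.

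Throughout, $v$ is a place of residue characteristic $p$, and $\ell\neq p$ is a prime. We fix an isomorphism $\Qlb\cong\mathbf{C}$. The groups $G(F)$ are discrete, and $\Zl[X]$ is the free $\Zl$-module on a set $X$. The support of a module is the set of prime ideals at which its localisation is non-zero.

\section{Smooth representations with $\ell$-adic coefficients}

\subsection{Two idempotents in the Bernstein centre}\label{sec_idem}
For a reductive group $G$ over $F_v$, let $\ZB_v$ be the centre of the category of smooth $\Zl[G(F_v)]$-modules. This commutative ring acts on every such module and commutes with every morphism.

Suppose first that $G$ is absolutely almost simple, simply connected and anisotropic. Then $G=\SL_1(D)$ for a central division algebra $D$ over $F_v$, of degree $n$ say. Put $q=q_v$. Reduction modulo the maximal ideal $\mathfrak{p}_D$ maps $G(F_v)$ onto the norm one subgroup of $\F_{q^n}^\times$, with pro-$p$ kernel. Let $N_v\leq G(F_v)$ be the preimage of the prime-to-$\ell$ part of this cyclic group. Then $N_v$ is normal in $D^\times$, has pro-order prime to $\ell$, and has $\ell$-power index in $G(F_v)$. Averaging over $N_v$ defines an idempotent $e_{N_v}\in\ZB_v$. We set
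\[
e_v=1-e_{N_v},
\]
so that $M=e_vM$ if and only if $M^{N_v}=0$.

Suppose next that $G=\GL_n$. Let $K_v(r)\leq\GL_n(\mathcal{O}_{F_v})$ be the principal congruence subgroup of level $r$. The decomposition by depth over $\Z[1/p]$ (\cite{Dat09}, Appendix A) gives an idempotent $e_0\in\ZB_v$ such that $e_0M$ is the submodule generated by $M^{K_v(1)}$. We write $\mathfrak{n}_1\leq \ZB_v$ for the maximal ideal annihilating the trivial representation $\F_\ell$. Note that $e_0\notin\mathfrak{n}_1$.

\subsection{The local lemmas}
For an irreducible smooth $\Qlb$-representation $\Pi$ of $D^\times$, let $\phi_\Pi:W_{F_v}\to\GL_n(\Qlb)$ be the semisimple Langlands parameter of its Jacquet--Langlands transfer.

\begin{Lemma}\label{Lem_division}
If the image of $\phi_\Pi(I_v)$ in $\PGL_n(\Qlb)$ is an $\ell$-group, then $N_v$ acts trivially on $\Pi$.
\end{Lemma}
\begin{proof}
Wild inertia is pro-$p$, so it acts through a scalar character, which is invariant under conjugation by $W_{F_v}$. By the Schur--Zassenhaus theorem, this character has a unique extension of $p$-power order to $I_v$. The extension is $W_{F_v}$-invariant by uniqueness. It extends further to $W_{F_v}$, since $W_{F_v}/I_v\cong\Z$. Twisting $\Pi$ by a character of the reduced norm does not change its restriction to $\SL_1(D)$. We may therefore assume that $\phi_\Pi$ is tamely ramified.

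The correspondence in this case is described in \cite{BH11}. The representation $\Pi$ is trivial on $1+\mathfrak{p}_D$. The characters of $\F_{q^n}^\times$ that occur in $\Pi|_{\mathcal{O}_D^\times}$ form one orbit $\{\chi^{q^j}\}$. The same characters, pulled back along the surjection $I_v\to\F_{q^n}^\times$, are those that occur in $\phi_\Pi|_{I_v}$.

The hypothesis thus implies that $\chi^{q-1}$ has $\ell$-power order. The norm one subgroup of $\F_{q^n}^\times$ is the group of $(q-1)$-th powers. Hence each $\chi^{q^j}$ has $\ell$-power order on it, and is trivial on the image of $N_v$.
\end{proof}

\begin{Lemma}\label{Lem_nilpotent}
Let $r\geq 1$ and view $\psi_\beta$ as a character of $K_v(r)$ with values in $\Z[1/p,\zeta_p]^\times$. Let $M$ be its compact induction to $\GL_n(F_v)$. If $M^{K_v(1)}\neq 0$, then $\beta$ is nilpotent.
\end{Lemma}
\begin{proof}
By Mackey's formula, $\psi_\beta$ is trivial on $K_v(r)\cap gK_v(1)g^{-1}$ for some $g$. By the Cartan decomposition, we may conjugate $\beta$ and assume that $g=\mathrm{diag}(\varpi^{a_1},\dots,\varpi^{a_n})$, where $\varpi$ is a uniformiser and $a_1\leq\dots\leq a_n$. Then $gK_v(1)g^{-1}$ contains every upper triangular element of $K_v(r)$. So $\beta$ is orthogonal to all upper triangular matrices under the trace form, that is, it is strictly upper triangular.
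\end{proof}

\section{Preliminaries on the homology of groups of rational points}

\subsection{The general theory}
In this subsection $G$ is any connected reductive group over $F$, assumed anisotropic if $F$ is a function field.

\subsubsection{Hecke actions}
Fix a compact open subgroup $K^\circ=\prod_wK^\circ_w$ of $G(\A^\infty)$. For $G=\GL_n$ we take $K_w^\circ=\GL_n(\mathcal{O}_{F_w})$. Call a finite set $T$ of places \textit{admissible} if it contains $v$, the places above $\ell$, and the places where $K_w^\circ$ is not hyperspecial. For $w\notin T$ let
\[
\mathcal{H}_w=\mathrm{End}_{G(F_w)}\big(\Zl[G(F_w)/K_w^\circ]\big)
\]
be the spherical Hecke algebra. If $\varepsilon:\Zl[G(F_w)/K^\circ_w]\to\Zl$ is the augmentation, the degree character is defined by $\varepsilon\circ t=\deg(t)\varepsilon$. Put
\[
\T^T=\bigotimes_{w\notin T}\mathcal{H}_w,\qquad R^T=\T^T\otimes_{\Zl}\ZB_v,\qquad C^T=\Zl\Big[G(\A^T)\big/\prod_{w\notin T}K^\circ_w\Big].
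\]
For a smooth $\Zl[G_T]$-module $V$, the commutative ring $R^T$ acts on $V\otimes C^T$ and commutes with $G(F)$. For a compact open subgroup $J\leq G_T$, we get the $R^T$-modules
\[
H_i(T,J)=H_i\big(G(F),\Zl[G_T/J]\otimes C^T\big).
\]

Each $H_i(T,J)$ is finitely generated over $\Zl$. Indeed, it is a finite sum of homology groups of arithmetic groups in characteristic zero, so that \cite{BS73} applies. In positive characteristic it is a finite sum of homology groups of finite groups, by \cite{Har69}.

If $F$ is a number field and $K=J\prod_{w\notin T}K^\circ_w$ is neat, then $H_i(T,J)=H_i(X_K,\Zl)$, where $X_K$ is the locally symmetric space of level $K$. A maximal ideal in its support is then also in the support of $H^i(X_K,\F_\ell)$, by Nakayama's lemma and duality. Note that enlarging $T$ only restricts the Hecke action to a subalgebra.

\begin{Lemma}\label{Lem_support}
Let $\mathcal{B}$ be a basis of neighbourhoods of the identity in $G_T$ consisting of compact open subgroups, and let $V$ be a smooth $\Zl[G_T]$-module. Every prime of $R^T$ in the support of $H_*(G(F),V\otimes C^T)$ is in the support of $H_*(T,J)$ for some $J\in\mathcal{B}$.
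\end{Lemma}
\begin{proof}
Every smooth module is a quotient of a direct sum of modules $\Zl[G_T/J]$ with $J\in\mathcal{B}$. So $V$ has a resolution $V_\bullet\to V$ by such sums. As $C^T$ is free over $\Zl$, we get an $R^T$-linear first quadrant spectral sequence
\[
E^1_{a,b}=H_b(G(F),V_a\otimes C^T)\Rightarrow H_{a+b}(G(F),V\otimes C^T).
\]
Now localise at the given prime.
\end{proof}

In particular, taking $V=\Zl[G_T/J]$, we may always shrink the level at $T$.

\subsubsection{The key proposition}
Let $S$ be a set of places with $v\notin S$. For an admissible set $T$, let $\mathfrak{a}^T_S\leq R^T$ be the ideal generated by the elements $t-\deg(t)$, where $t\in\mathcal{H}_w$ and $w\in S\setminus T$.

\begin{Def}\label{Def_Eis}
A maximal ideal $\mathfrak{n}\leq\ZB_v$ is \textit{$S$-Eisenstein} if, for some $T$ and $J$, there is a maximal ideal of $R^T$ in the support of $H_*(T,J)$ that contains both $\mathfrak{n}$ and $\mathfrak{a}_S^T$.
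\end{Def}

\begin{Prop}\label{Prop_key}
Let $M$ be a smooth $\Zl[G(\A^S)]$-module and let $\mathfrak{n}\leq\ZB_v$ be a maximal ideal. If $H_*(G(F),M)_{\mathfrak{n}}\neq 0$, then $\mathfrak{n}$ is $S$-Eisenstein.
\end{Prop}
\begin{proof}
Resolving $M$ as in the proof of Lemma \ref{Lem_support}, we reduce to the case $M=\Zl[G(\A^S)/K^S]$, where $K^S=\prod_{w\notin S}K_w$ and $K_w=K^\circ_w$ for almost all $w$. For a finite subset $S_0\subset S$, put
\[
M_{S_0}=\Zl\Big[G(\A^{S_0})\big/K^S\prod_{w\in S\setminus S_0}K^\circ_w\Big].
\]
Forgetting coordinates gives $G(F)$-equivariant, $\ZB_v$-linear surjections $M_{S_0}\to M_{S_1}\to M$ for $S_0\subset S_1$. Two basis elements of $M_{S_0}$ with the same image in $M$ differ at finitely many places, all in $S$. Hence $M=\varinjlim M_{S_0}$. Homology and localisation commute with filtered colimits, so there are $S_0$ and $i$ such that
\begin{equation}\label{eq_colim}
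H:=H_i(G(F),M_{S_0})\to H_i(G(F),M)
\end{equation}
is non-zero after localisation at $\mathfrak{n}$.

Choose an admissible set $T$ containing $S_0$ and all $w\notin S$ with $K_w\neq K_w^\circ$. Then $M_{S_0}=V\otimes C^T$ for a smooth $G_T$-module $V$, so $R^T$ acts on $H$. For $w\in S\setminus T$, the map $M_{S_0}\to M$ factors through the augmentation at $w$. Its composite with $t-\deg(t)$ is therefore zero for all $t\in\mathcal{H}_w$. Thus \eqref{eq_colim} factors through $H/\mathfrak{a}_S^TH$, and
\[
(H/\mathfrak{a}_S^TH)_{\mathfrak{n}}\neq 0.
\]

It follows that there is a prime $\mathfrak{p}\leq R^T$ in the support of $H$ that contains $\mathfrak{a}_S^T$, and whose preimage $\mathfrak{q}$ in $\ZB_v$ is contained in $\mathfrak{n}$. By Lemma \ref{Lem_support}, $\mathfrak{p}$ is in the support of some $H_j(T,J)$. So $\ZB_v/\mathfrak{q}\subset R^T/\mathfrak{p}$ are domains that are finite over $\Zl$. Both are therefore local, and the inclusion is a local homomorphism. The maximal ideal of $R^T$ containing $\mathfrak{p}$ then contains $\mathfrak{n}$, and it is in the support of $H_j(T,J)$.
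\end{proof}

\subsection{Automorphic Galois representations}

\subsubsection{Reciprocity at an anisotropic place}
Let $G$ be as in the introduction and let $v\in A$, so that $G_{F_v}=\SL_1(D)$ with $D$ of degree $n$. Let $T$ be admissible and let $w\notin T$ be a place at which $G$ is split. As $G$ is simply connected, the Satake isomorphism identifies $\mathcal{H}_w$ with the representation ring of $\PGL_n$ tensored with $\Zl$ (cf. \cite{Gro98}). Let $P_w(X)\in\mathcal{H}_w[X]$ correspond to the characteristic polynomial of the adjoint action of $\PGL_n$ on $\mathfrak{gl}_n$. The trivial representation has Satake parameter $\mathrm{diag}(1,q_w,\dots,q_w^{n-1})$, so the degree character sends $P_w(X)$ to
\begin{equation}\label{eq_trivial}
\prod_{1\leq a,b\leq n}(X-q_w^{a-b}).
\end{equation}

\begin{Def}\label{Def_rec}
We say that $G$ \textit{satisfies reciprocity at $(v,\ell)$} if the following holds for all $T$ and $J$. Let $\theta:\T^T\to\Flb$ be a homomorphism whose kernel is in the support of $e_vH_*(T,J)$. Then there are
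\begin{itemize}
\item a finite Galois extension $E/F$, unramified at $v$, over which $G$ is an inner form,
\item a continuous, almost everywhere unramified representation $r:\Gal_E\to\GL_{n^2}(\Qlb)$, and
\item an irreducible smooth representation $\Pi$ of $D^\times$ that is non-trivial on $N_v$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item[(i)] For almost all $w$ that split completely in $E$, and all $w'\mid w$, the characteristic polynomial of $r(\mathrm{Frob}_{w'})$ reduces to $\theta(P_w(X))$.
\item[(ii)] For some choice of inertia group $I_v\leq\Gal_E$ above $v$, we have $(r|_{I_v})^{\mathrm{ss}}\cong(\phi_\Pi\otimes\phi_\Pi^\vee)|_{I_v}$.
\end{enumerate}
\end{Def}

Since only the adjoint representation appears, the definition is insensitive to twists, to duals and to the normalisation of Frobenius.

\subsubsection{Function fields}
\begin{Prop}\label{Prop_ff}
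If $F$ is a function field, then $G$ satisfies reciprocity at $(v,\ell)$.
\end{Prop}
\begin{proof}
We use the following results.
\begin{itemize}
\item To a cuspidal automorphic representation $\pi$ of $G$, V. Lafforgue \cite{Laf18} attaches a continuous parameter $\sigma:\Gal_F\to{}^LG(\Qlb)$. At almost all places it is unramified and matches the Satake parameter of $\pi$.
\item The semisimplification of $\sigma|_{W_{F_v}}$ is the Fargues--Scholze parameter of $\pi_v$ (\cite{LH23}, Theorem A).
\item The Fargues--Scholze parameter of an irreducible representation $\Pi$ of $D^\times$ is $\phi_\Pi$. The parameter of a constituent of $\Pi|_{\SL_1(D)}$ is the image of $\phi_\Pi$ in $\PGL_n$ (\cite{LH23}, Theorem D, and \cite{FS21}, Theorem I.9.6).
\end{itemize}

By Lemma \ref{Lem_support} we may assume that $J$ is pro-$p$. Put $K=J\prod_{w\notin T}K_w^\circ$. The stabilisers for the action of $G(F)$ on $G(\A^\infty)/K$ are finite $p$-groups. Hence $H_*(T,J)$ is concentrated in degree zero, where it is the free module on the finite set $G(F)\backslash G(\A^\infty)/K$.

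In particular, $e_vH_*(T,J)$ is torsion free, so $\theta$ lifts to an eigensystem in $e_vH_0(T,J)\otimes\Qlb$. This eigensystem belongs to an automorphic representation $\pi$ with $e_v\pi_v\neq 0$, and $\pi$ is cuspidal because $G$ is anisotropic. Choose an irreducible representation $\Pi$ of $D^\times$ whose restriction contains $\pi_v$. Let $E$ be the smallest extension of $F$ over which $G$ is inner. The place $v$ splits in $E$, since $G_{F_v}$ is inner. We take for $r$ the composite of $\sigma|_{\Gal_E}$ with the adjoint representation on $\mathfrak{gl}_n$.
\end{proof}

\subsubsection{Totally real fields}
Let $F$ be totally real and let $G=\SL_1(B)$, with $B$ ramified at $v$. Here $H_*(T,J)$ can have torsion. To lift its eigensystems we pass to a unitary group.

Choose a totally imaginary quadratic extension $E/F$ in which $v$ splits. Consider the $F$-groups
\[
\widetilde{U}=(B^\times\times E^\times)/\{(x,x^{-1}):x\in F^\times\},\qquad U=\ker\big(\mathrm{Nrd}\cdot \mathrm{N}_{E/F}:\widetilde U\to\mathbf{G}_m\big).
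\]
Both have derived group $G$, and the torus $U/G$ is compact at the real places. If $w$ splits in $E$, there is an isomorphism $U(F_w)\cong B_w^\times$ that is the identity on $G(F_w)$.

If $B$ is split at some real place, the locally symmetric spaces $X_{K_U}$ of $U$ are compact Shimura varieties of Hodge type, for the symplectic embedding of \cite{Del71}, \S6. Let $\omega$ be the ample automorphic line bundle given by this embedding. We need the following form of \cite{Sch15}, Theorem IV.3.1, which is obtained from the statement for completed cohomology by the Hochschild--Serre spectral sequence.

\begin{Th}[Scholze]\label{Thm_Scholze}
Let $K_U=K_U^\ell K_{U,\ell}$ with $K_U^\ell$ sufficiently small, and let $\T$ be a commutative $\Zl$-subalgebra of the Hecke algebra of level $K_U^\ell$. Every homomorphism $\T\to\Flb$ whose kernel is in the support of $H^*(X_{K_U},\F_\ell)$ is the reduction of an eigensystem in $H^0(X_{K_U^\ell K'},\omega^{\otimes k})$, for some level $K'$ at $\ell$ and some even $k>0$.
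\end{Th}

\begin{Prop}\label{Prop_tr}
The group $G=\SL_1(B)$ satisfies reciprocity at $(v,\ell)$.
\end{Prop}
\begin{proof}
We first move $\theta$ to $U$. Enlarge $T$ and apply Lemma \ref{Lem_support}. We may then assume that $K=J\prod_{w\notin T}K^\circ_w$ equals $K_U\cap G(\A^\infty)$, where $K_U\leq U(\A^\infty)$ is a product of local subgroups that are hyperspecial outside $T$ and as small as we like at $T$. The rational points of $U/G$ are discrete in its finite adelic points. We can therefore arrange that $K_U$ is neat and that
\[
U(F)\cap G(\A^\infty)K_U=G(F).
\]
It follows that the induction of $\Zl[G(\A^\infty)/K]$ from $G(F)$ to $U(F)$ is the direct summand of $\Zl[U(\A^\infty)/K_U]$ spanned by $U(F)G(\A^\infty)K_U/K_U$. By Shapiro's lemma, $H_*(T,J)$ is a direct summand of $H_*(X_{K_U},\Zl)$.

Let $w\notin T$ split in $E$. For diagonal $g\in\SL_2(F_w)$, the map
\[
\SL_2(\mathcal{O}_{F_w})\,g\,\SL_2(\mathcal{O}_{F_w})/\SL_2(\mathcal{O}_{F_w})\to \GL_2(\mathcal{O}_{F_w})\,g\,\GL_2(\mathcal{O}_{F_w})/\GL_2(\mathcal{O}_{F_w})
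\]
is bijective. This embeds $\mathcal{H}_w$ in the spherical Hecke algebra of $U(F_w)\cong\GL_2(F_w)$. Since $N_v$ is normal in $U(F_v)\cong D^\times$, the idempotent $e_v$ also defines a central Hecke operator for $U$ at $v$. Let $\T$ be the algebra generated by $e_v$ and these $\mathcal{H}_w$. The inclusion of the summand is $\T$-linear. Hence the character of $\T$ that agrees with $\theta$ on each $\mathcal{H}_w$ and sends $e_v$ to $1$ occurs in $H^*(X_{K_U},\F_\ell)$.

We now lift this character. If $B$ is totally definite, then $X_{K_U}$ is a finite set and it lifts to a function on that set. Otherwise we apply Theorem \ref{Thm_Scholze}. In both cases we get a cuspidal automorphic representation $\pi$ of $U$ whose eigenvalues lift those of $\theta$ at the places $w\notin T$ split in $E$, and such that $N_v$ acts non-trivially on $\pi_v$. At a real place where $B$ ramifies, $\pi$ is trivial on $\mathrm{SU}(2)$. At any other real place, its restriction to $\SL_2(\mathbf{R})$ is a discrete series representation of even weight.

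By the main theorem of \cite{LS19}, every cuspidal representation of $U$ occurs in the restriction of a cuspidal representation of $\widetilde{U}$. Choose one for $\pi$ and pull it back to $B^\times$. We obtain an automorphic representation $\tau$ of $B^\times$ such that $\tau_w$ is a twist of $\pi_w$ whenever $w$ splits in $E$. It is not one-dimensional, since $N_v$ acts non-trivially on $\tau_v$.

The Jacquet--Langlands transfer of $\tau$ is therefore cuspidal, and is a discrete series of even weight at every real place. After a twist we may assume that its central character has finite order. Indeed, the square root of the central character on the identity component of $(F\otimes\mathbf{R})^\times$ is trivial on a finite index subgroup of $\mathcal{O}_F^\times$, so it extends to a Hecke character by Chevalley's congruence theorem for units.

The transfer now comes from a Hilbert cusp form of even weights that is square-integrable at $v$. By \cite{Car86}, it has an $\ell$-adic Galois representation $\rho$ that is compatible with the local Langlands correspondence at every place not above $\ell$. We take $\Pi=\tau_v$ and $r=(\rho\otimes\rho^\vee)|_{\Gal_E}$.
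\end{proof}

\subsubsection{CM fields}
For $\GL_n$ we use the following, which is \cite{Hev26}, Theorem 4.2. The Galois representations in it are those of \cite{Sch15}.

\begin{Th}[Hevesi]\label{Thm_Hevesi}
Let $F$ be a CM field such that $p$ splits in an imaginary quadratic subfield of $F$, and let $G=\GL_n$. Let $T$ be the set of places above a finite set of primes that contains $p$, $\ell$ and the primes ramified in $F$. Let $K=\prod_wK_w\leq K^\circ$ be neat, with $K_w=K_w^\circ$ for $w\notin T$. Let $\mathfrak{m}\leq R^T$ be a maximal ideal in the support of $H^*(X_K,\F_\ell)$, and let $\overline\rho_{\mathfrak{m}}:\Gal_F\to\GL_n(\Flb)$ be the semisimple representation attached to $\mathfrak{m}\cap\T^T$. Then $\mathfrak{m}\cap\ZB_v$ corresponds to $(\overline\rho_{\mathfrak{m}}|_{W_{F_v}})^{\mathrm{ss}}$ under the semisimple mod $\ell$ local Langlands correspondence.
\end{Th}

It is essential for us that neither $\overline\rho_{\mathfrak{m}}$ nor $K_v$ is restricted.

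\section{Vanishing of twisted homology}

\subsection{Formulation of the vanishing theorems}
Call a set $S$ of places \textit{thick at $v$} if $v\notin S$ and there is a finite Galois extension $L/F$, unramified at $v$, such that the places that split completely in $L$ and are not in $S$ have density zero.

\begin{Th}\label{Thm_aniso}
Let $G$ be absolutely almost simple, simply connected and anisotropic at $v$, and assume that it satisfies reciprocity at $(v,\ell)$. Let $S$ be thick at $v$. If $M$ is a smooth $\Zl[G(\A^S)]$-module with $M^{N_v}=0$, then $H_*(G(F),M)=0$.
\end{Th}

\begin{Th}\label{Thm_GL}
Let $F$ be a CM field such that $p$ splits in an imaginary quadratic subfield of $F$. Let $S$ be a set of places of density one with $v\notin S$, and let $M$ be a smooth $\Zl[\GL_n(\A^S)]$-module. Then
\[
H_*(\GL_n(F),M)_{\mathfrak{n}}=0
\]
for every maximal ideal $\mathfrak{n}\neq\mathfrak{n}_1$ of $\ZB_v$. In particular, $H_*(\GL_n(F),M)=0$ if $M^{K_v(1)}=0$.
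\end{Th}

\begin{Rem}
Theorem \ref{Thm_aniso} is false for finite $S$. If $B$ is totally definite, the $S$-arithmetic subgroups of $\SL_1(B)$ have non-zero Euler characteristic, so their rational homology grows with the level at $v$.
\end{Rem}

\subsection{The proofs}

\subsubsection{Proof of Theorem \ref{Thm_aniso}}
We show that the localisation at every maximal ideal $\mathfrak{n}\leq\ZB_v$ vanishes. If $e_v\in\mathfrak{n}$, this holds because $1-e_v$ kills $M$. Suppose that $e_v\notin\mathfrak{n}$. By Proposition \ref{Prop_key}, it is enough to show that $\mathfrak{n}$ is not $S$-Eisenstein.

Assume that it is, and let $\mathfrak{m}\leq R^T$ be as in Definition \ref{Def_Eis}. Embedding $R^T/\mathfrak{m}$ in $\Flb$ gives a homomorphism $\theta:\T^T\to\Flb$. It equals the degree character on $\mathcal{H}_w$ for $w\in S\setminus T$. Since $e_v\notin\mathfrak{m}$, its kernel is in the support of $e_vH_*(T,J)$. Let $E$, $r$ and $\Pi$ be as in Definition \ref{Def_rec}. Let $L$ be as in the definition of thickness, and put $L'=LE$.

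Let $\overline\epsilon$ be the mod $\ell$ cyclotomic character. We claim that
\begin{equation}\label{eq_cheb}
\det(X-r(g))\equiv\prod_{1\leq a,b\leq n}\big(X-\overline\epsilon(g)^{a-b}\big)\qquad\text{for all }g\in\Gal_{L'},
\end{equation}
modulo the maximal ideal of $\overline{\Z}_\ell$. By \eqref{eq_trivial} and Definition \ref{Def_rec} (i), this holds for the Frobenius elements above almost all $w\in S$ that split completely in $L'$. The corresponding places of $L'$ have density one. Both sides of \eqref{eq_cheb} are locally constant class functions with values in $\Flb[X]$, so the claim follows from the Chebotarev density theorem.

As $L'/F$ is Galois and unramified at $v$, we have $I_v\leq\Gal_{L'}$. The character $\overline\epsilon$ is trivial on $I_v$, because $\ell\neq p$. By \eqref{eq_cheb} and Definition \ref{Def_rec} (ii), the eigenvalues of $(\phi_\Pi\otimes\phi_\Pi^\vee)(g)$ for $g\in I_v$ are roots of unity congruent to $1$. They therefore have $\ell$-power order. Since $\phi_\Pi(I_v)$ is finite, its image in $\PGL_n(\Qlb)$ is an $\ell$-group. By Lemma \ref{Lem_division}, $N_v$ acts trivially on $\Pi$, which is a contradiction. \qed

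\subsubsection{Proof of Theorem \ref{Thm_intro}}
Let $S$ be the complement of $A$. Then $G(\A^S)=G_A$, and $S$ is thick at every $v\in A$. Fix $\ell\nmid P$ and put $N=\prod_{v\in A}N_v$. This is a normal subgroup of $G_A$, of $\ell$-power index and of pro-order prime to $\ell$.

Let $M$ be a smooth $\Zl[G_A]$-module with $M^N=0$. The commuting idempotents $e_{N_v}$ split $M$ into finitely many summands, and each summand has no $N_v$-invariants for some $v\in A$. Theorem \ref{Thm_aniso}, together with Propositions \ref{Prop_ff} and \ref{Prop_tr}, therefore gives
\begin{equation}\label{eq_N}
M^N=0\quad\Longrightarrow\quad H_*(G(F),M)=0.
\end{equation}

For (i), let $K'\leq K\leq G_A$ be the open subgroups defining $\Gamma'\leq\Gamma$, and let $\ell\nmid mP$. Since $G(F)$ is dense in $G_A$, we have $[K:K']=m$. Moreover, Shapiro's lemma identifies $H_*(\Gamma',\Zl)\to H_*(\Gamma,\Zl)$ with the map on $G(F)$-homology induced by the surjection
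\[
\Zl[G_A/K']\to\Zl[G_A/K].
\]
The index $[NK:NK']$ is a power of $\ell$ that divides $m$, so $NK=NK'$. The surjection is thus an isomorphism on $N$-coinvariants. Taking $N$-coinvariants is exact and agrees with taking $N$-invariants, so \eqref{eq_N} applies to the kernel. Hence \eqref{eq_main} becomes an isomorphism after tensoring with $\Zl$, for every $\ell\nmid mP$. It is therefore an isomorphism.

For (ii), view $V$ as a smooth $K$-module. The submodule $V^{K\cap N}$ is zero, for otherwise $V$ would be a non-trivial simple $\F_\ell$-representation of the $\ell$-group $K/(K\cap N)$. Since $N$ is normal, $\mathrm{Ind}_K^{G_A}V$ has no $N$-invariants. By Shapiro's lemma and \eqref{eq_N}, we get $H_*(\Gamma,V)=0$. The statement for cohomology follows because $H^i(\Gamma,V)$ is dual to $H_i(\Gamma,V^\vee)$. \qed

\subsubsection{Proof of Theorem \ref{Thm_GL}}
By Proposition \ref{Prop_key}, we must show that every $S$-Eisenstein ideal $\mathfrak{n}$ equals $\mathfrak{n}_1$. Let $\mathfrak{m}\leq R^T$ be as in Definition \ref{Def_Eis}. After enlarging $T$ and applying Lemma \ref{Lem_support}, we may assume that $\mathfrak{m}$ is in the support of $H^*(X_K,\F_\ell)$, with $T$ and $K$ as in Theorem \ref{Thm_Hevesi}.

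The constant function in $H^0(X_K,\F_\ell)$ defines a maximal ideal $\mathfrak{m}_1$ in the same support. It contains $\mathfrak{a}_S^T$, and $\mathfrak{m}_1\cap\ZB_v=\mathfrak{n}_1$. The Hecke eigenvalues of $\mathfrak{m}$ and $\mathfrak{m}_1$ agree on $S\setminus T$, which has density one. So $\overline\rho_{\mathfrak{m}}\cong\overline\rho_{\mathfrak{m}_1}$ by the theorems of Chebotarev and Brauer--Nesbitt. Applying Theorem \ref{Thm_Hevesi} to both ideals gives $\mathfrak{n}=\mathfrak{n}_1$.

If $M^{K_v(1)}=0$, then $M$ is killed by $e_0\notin\mathfrak{n}_1$, so the localisation at $\mathfrak{n}_1$ vanishes as well. \qed

\subsubsection{Proof of Theorem \ref{Thm_introGL}}
Suppose that $\beta$ is not nilpotent. Let $M$ be the compact induction of $\psi_{-\beta}$ from $K_v(r)$ to $\GL_n(F_v)$, with coefficients in $\Z[1/p,\zeta_p]$. Since $\Gamma(v^r)/\Gamma(v^{r+1})$ is a $p$-group, the $\psi_\beta$-eigenspace is isomorphic to $H_i(\Gamma(v^r),\psi_{-\beta})$. As $\GL_n(F)$ is dense in $\GL_n(F_v)$, Shapiro's lemma identifies this group with $H_i(\GL_n(F),M)$.

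By Lemma \ref{Lem_nilpotent}, $M^{K_v(1)}=0$. The same holds for $M\otimes_{\Z}\Zl$, because $K_v(1)$ is pro-$p$. Apply Theorem \ref{Thm_GL} with $S$ the set of all places other than $v$. It gives $H_i(\GL_n(F),M)\otimes_{\Z}\Zl=0$ for every $\ell\neq p$. Since $p$ is invertible on this group, the group is zero. \qed

\end{document}
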